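\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={150mm,240mm},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{problem}[thm]{Problem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\P{\mathbb{P}}\def\K{\mathbb{K}}\def\Sm{\mathbb{S}}
\def\Oc{\mathcal{O}}\def\Qb{\overline{\mathbb{Q}}}
\def\ctr{\mathbin{\lrcorner}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Sym}{Sym}

\title{On constant curves in generic hypersurfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a very general hypersurface of degree $d\geqslant n+2$ in $\P^n$, the curves whose normalization is defined over $\Qb$ are not Zariski dense, with no restriction on their genus or degree. We deduce this from an inequality of Lang--Vojta type in which ramification over algebraic points is not counted.

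\medskip\noindent\textsc{R\'esum\'e.}
Sur une hypersurface tr\`es g\'en\'erale de degr\'e $d\geqslant n+2$ de $\P^n$, les courbes dont la normalis\'ee est d\'efinie sur $\Qb$ ne sont pas Zariski-denses. Nous le d\'eduisons d'une in\'egalit\'e de type Lang--Vojta qui ne compte pas la ramification au-dessus des points alg\'ebriques.
\end{abstract}
\maketitle

\section{Introduction}

Let $k\subset\C$ be a countable algebraically closed field, for instance $k=\Qb$. An integral curve in a complex projective variety is said to be \emph{constant} if its normalization can be defined over $k$. Nothing is required of its embedding. A hypersurface $X\subset\P^n$, $n\geqslant3$, is said to be \emph{generic} if it has an equation whose coefficients are algebraically independent over $k$; a very general hypersurface is generic. A constant curve on a generic hypersurface follows it in all its small deformations without changing its own complex structure. Rational curves are the first examples, and the study of curves on generic hypersurfaces began with the following result \cite{Cle86,Ein88}.

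\begin{thm}[Clemens, Ein]\label{CE}
An integral curve $C$ of geometric genus $g$ on a very general hypersurface of degree $d$ in $\P^n$ satisfies $2g-2\geqslant(d-2n+1)\deg C$.
\end{thm}

The variational proof of Theorem \ref{CE} also excludes all constant curves when $d>2n$. Voisin \cite{Voi96} refined the method to exclude rational curves for $d\geqslant2n-2$ and $n\geqslant4$. In lower degree $X$ contains lines, so one has to allow an exceptional set. Coskun--Riedl \cite{CR22} bounded the degree of a curve in terms of its genus, outside the union of the lines, for $d\geqslant(3n+2)/2$. The conjectures of Lang and Vojta predict such a bound outside some proper closed subset as soon as $X$ is of general type, that is, for $d\geqslant n+2$. A proof of Vojta's conjecture, including a geometric inequality, was recently announced in \cite{OAI26}; see also \cite[\S1]{GHX26b}.

Inequalities in terms of the genus cannot confine constant curves of unbounded genus. Indeed, they are equally valid on hypersurfaces defined over $k$, where constant curves are dense. They therefore leave open the following extension of Lang's problem on rational curves.

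\begin{problem}\label{pb}
Can the constant curves be Zariski dense in a generic hypersurface of general type?
\end{problem}

Our first result answers this in every dimension and degree.

\begin{thmx}\label{A}
Let $X\subset\P^n$ be a generic hypersurface of degree $d\geqslant n+2$. Then there is a proper Zariski closed subset of $X$ which contains all the constant curves of $X$.
\end{thmx}

The bound cannot be replaced by $d\geqslant n+1$, since a very general quartic surface contains infinitely many rational curves \cite{Che99}.

We obtain Theorem \ref{A} from a quantitative statement. For a non-constant map $\beta:\Gamma\to\P^1$ from a smooth connected projective curve, with ramification indices $e_p$, set
$$\Ram_k(\beta):=\sum_{\beta(p)\notin\P^1(k)}(e_p-1).$$

\begin{thmx}\label{B}
For $X$ as in Theorem \ref{A}, there are a proper Zariski closed subset $Z\subset X$ and $\varepsilon>0$ with the following property. For every smooth connected complex projective curve $\Gamma$, every morphism $f:\Gamma\to X$ with $f(\Gamma)\not\subset Z$, and every non-constant $\beta:\Gamma\to\P^1$,
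$$\varepsilon\deg f^*\Oc(1)\leqslant\Ram_k(\beta).$$
\end{thmx}

A map $\beta$ of degree at most $g+1$ gives $\varepsilon\deg f^*\Oc(1)\leqslant4g$, a bound of the usual kind. What is new is that the infinitely many places of $\P^1(k)$ contribute nothing, not even an additive constant.

\begin{corx}\label{Cor}
For every irreducible variety $V$ over $k$, every non-constant rational map $V_\C\dashrightarrow X$ has image in $Z$.
\end{corx}

The proofs do not use \cite{OAI26}. They concern algebraic curves only: we do not answer the question of Guo--Hou--Xie \cite[\S1.8]{GHX26a} on entire curves in the same range of degrees.

Several ideas are borrowed. The Wronskians are variants of those of Brotbek \cite{Bro17}, viewed as determinants on jets of sections as in Deng \cite{Den20}. The gain of a harmonic sum from jets of high order is due to Demailly \cite{Dem11}. Turning a finite jet into an exact polynomial curve is the idea of a recent algebraic proof of the Miyaoka--Mori criterion, described in \cite[\S1.6]{GHX26a}. Viewing $X$ as a section of a larger non-uniruled variety is in the spirit of Riedl--Yang \cite{RY22}. Heights on ultraproducts come from the globally valued fields of Ben Yaacov and Hrushovski.

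The plan is the following. In \S\ref{sec:small} we encode a sequence of curves as a point over a field with a height and with derivations, and we introduce the Wronskians. In \S\ref{sec:bb} we prove a form of bend-and-break for such a point. In \S\ref{sec:main} we apply it to three double covers of linear spaces, in order to bound a certain Hilbert function from above, and we contradict these bounds by Castelnuovo theory.

\section{Small functions and Wronskians}\label{sec:small}

In \S\S\ref{sec:small}--\ref{sec:bb} we fix smooth connected complex projective curves $\Gamma_i$, non-constant maps $\beta_i:\Gamma_i\to\P^1$ and positive integers $N_i$ such that
\begin{equation}\label{ram}
\Ram_k(\beta_i)=o(N_i).
\end{equation}
Limits in $i$, and the words ``almost all $i$'', refer to a fixed non-principal ultrafilter.

\subsection{Heights and small functions}

Let $K$ be the ultraproduct of the fields $\C(\Gamma_i)$, and let $\K$ be an algebraic closure of $K$. A point $z\in\P^M(\K)$ is represented by maps $z_i:\Gamma_i'\to\P^M$, where $\Gamma'_i\to\Gamma_i$ are covers of bounded degree. Its \emph{height} is
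$$\hgt(z):=\lim_i\frac{\deg z_i^*\Oc(1)}{[\Gamma_i':\Gamma_i]\,N_i}\in[0,\infty].$$
Deleting coordinates does not increase the height. The height of a subspace of $\K^M$ is that of its Pl\"ucker point; it is minus the normalized degree of the corresponding subbundles of the trivial bundle.

\begin{dfn}
An element $g\in\K$ is \emph{small} if $\hgt(1:g)=0$. We write $\Sm$ for the set of small elements.
\end{dfn}

By the elementary inequalities for degrees of rational functions, $\Sm$ is an algebraically closed subfield of $\K$ containing $\C$. A point or a subspace has height zero if and only if it is defined over $\Sm$.

The minimal polynomial over $K$ of a small element has small coefficients and small discriminant. The covers of $\Gamma_i$ which it defines thus have $o(N_i)$ branch points, and \eqref{ram} persists on them. Passing to such covers, and multiplying $N_i$ by their degree, \emph{we may assume that any finitely many given small elements lie in $K$}. We do so without further mention.

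\subsection{Tame derivations}

\begin{dfn}
A derivation $D=(D_i)$ of $K$ is \emph{tame} if there are effective divisors $B_i$ on $\Gamma_i$, of degree $o(N_i)$, such that $D_i(\Oc_{\Gamma_i,p})\subset\Oc_{\Gamma_i}(B_i)_p$ for every $p\in\Gamma_i$.
\end{dfn}

The $D_i$ are not assumed to be $\C$-linear. If $g\in\C(\Gamma_i)$ has polar divisor $A$, then the poles of $D_ig=-g^2D_i(1/g)$ are bounded by $2A+B_i$. So a tame derivation preserves the elements of $K$ of finite height, and its extension to $\K$ preserves $\Sm$.

Fix a transcendence basis $\mathfrak B$ of $\C$ over $k$. For $a\in\mathfrak B$, extend the partial derivative $\partial_a$ from $k(\mathfrak B)$ to $\C$, then to $\C(\Gamma_i)$ by $\partial_a\beta_i=0$, and then to $\K$. These derivations commute.

\begin{lem}
Every $\Sm$-linear combination of the $\partial_a$ is tame.
\end{lem}

\begin{proof}
It suffices to treat $\partial_a$. Let $p\in\Gamma_i$ and $c=\beta_i(p)$. Replacing $\beta_i$ by $1/\beta_i$ if necessary, assume $c\neq\infty$. Write $\beta_i=c+u^e$, where $u$ is a formal parameter at $p$. Let $\partial_a$ act on $\C((u))$ termwise, with
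$$\partial_au=-\frac{\partial_ac}{e\,u^{e-1}}.$$
This derivation kills $\beta_i$, so it agrees with the given one on the algebraic extension $\C(\Gamma_i)$ of $\C(\beta_i)$. As $\partial_ac=0$ for $c\in k$, we can take for $B_i$ the part of the ramification divisor lying outside $\beta_i^{-1}(\P^1(k))$.
\end{proof}

Any element of $\K$ is killed by all but countably many $\partial_a$, whereas $\mathfrak B$ is uncountable. Given finitely many elements of $\K$, we can therefore choose a form whose coefficients are distinct $a\in\mathfrak B$ such that $\partial_a$ kills all the given elements. We call it a \emph{fresh} form. Its coefficients are algebraically independent over the field generated by $k$ and the given elements.

\subsection{Wronskians of jets}

Fix integers $b,\nu\geqslant1$ and put $\ell:=(b+1)\nu$. Let $\gamma=(\gamma_0,\ldots,\gamma_M)$ be a tuple of polynomials in $\tau$ modulo $\tau^{\ell+1}$. A \emph{Wronskian} $W(\gamma)$ is the determinant, in the basis $1,\tau,\ldots,\tau^\ell$, of $\ell+1$ elements of the form $\tau^a\gamma_\mu$ with $0\leqslant a<b\nu$. We give weight $j$ to the coefficient of $\tau^j$ in $\gamma_\mu$.

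\begin{lem}\label{wronskian}
\begin{enumerate}
\item[(i)] $W(u\gamma)=u(0)^{\ell+1}W(\gamma)$ for every scalar series $u(\tau)$.
\item[(ii)] Each non-zero $W$ is homogeneous of weight at least $\nu^2/2$.
\item[(iii)] Let $X'\subset\P^M_\K$ be defined by forms of degree at most $b$. Suppose that $\gamma$ satisfies these equations modulo $\tau^{\ell+1}$, that $\gamma(0)\neq0$, and that no rational curve of $X'$ passes through $[\gamma(0)]$. If all the $W(\gamma)$ vanish, then the jet $[\gamma]$ is constant modulo $\tau^{b\nu+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplication by $u$ has determinant $u(0)^{\ell+1}$, which gives (i). The coefficient of $\tau^j$ in $\tau^a\gamma_\mu$ has weight $j-a$, and is zero for $j<a$. Hence $W$ is homogeneous, and the indices $j=b\nu,\ldots,\ell$ contribute at least $1+2+\cdots+(\nu+1)$ to its weight. This gives (ii).

In (iii), the $\tau^a\gamma_\mu$ do not span $\K[\tau]/(\tau^{\ell+1})$. So some $u\neq0$ is orthogonal to all of them for the perfect pairing given by the coefficient of $\tau^\ell$ in a product. This means that $u\gamma$ is represented by polynomials of degree at most $\nu$. Write $u=\tau^cu_0$ with $u_0(0)\neq0$. Then $c\leqslant\nu$, and $u_0\gamma$ is congruent modulo $\tau^{b\nu+1}$ to a tuple $\gamma'$ of polynomials of degree at most $\nu$. An equation of $X'$ evaluated on $\gamma'$ has degree at most $b\nu$ and is divisible by $\tau^{b\nu+1}$, so it vanishes. Thus $\gamma'$ defines a map $\P^1\to X'$ through $[\gamma(0)]$, which must be constant.
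\end{proof}

\section{An asymptotic bend-and-break theorem}\label{sec:bb}

Let $\mathfrak D$ be the $\Sm$-span of finitely many $\partial_a$. Let $\kappa\subset\Sm$ be a field containing $k$, and let $\mathfrak h\subset\mathfrak D$ be the subspace of derivations vanishing on $\kappa$. The condition that $D\in\mathfrak h$ kill the affine coordinates of a point $z$ is linear, with coefficients in $\K$. We show that, in the absence of rational curves, it can be written with small coefficients.

\begin{thm}\label{bb}
Let $X'\subset\P^M$ be a closed subscheme defined over $\kappa$. Let $z\in X'(K)$ be a point of finite height which lies on no rational curve of $X'_\K$. Then the $\Sm$-subspace $\{D\in\mathfrak h\mid D\kappa(z)=0\}$ has codimension at most $\dim X'$ in $\mathfrak h$.
\end{thm}

\begin{proof}
The space $\mathfrak h$ is closed under brackets. Take a basis $D_1,\ldots,D_q$ in reduced echelon form with respect to the $\partial_a$. The brackets $[D_j,D_{j'}]$ have no component on the pivots, so they vanish. Write $Dg=(D_1g,\ldots,D_qg)$, and let $E\subset\K^q$ be spanned by the $Dg$ with $g\in\kappa(z)$. Its dimension $r$ is at most $\dim X'$. It suffices to prove that $\hgt(E)=0$, and we may assume $r\geqslant1$.

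After a linear change over $k$, all the coordinates $z_\mu$ are non-zero. Choose $g_1,\ldots,g_r$ among the $z_\lambda/z_0$ so that $Dg_1,\ldots,Dg_r$ is a basis of $E$. The Taylor map
$$g\longmapsto g(t):=\sum_\alpha\frac{D^\alpha g}{\alpha!}\,t^\alpha\in\K[[t_1,\ldots,t_q]]$$
is a homomorphism of $\kappa$-algebras which transforms $D_j$ into $\partial/\partial t_j$. Hence the Jacobian matrix of the series $(z_\lambda/z_0)(t)$ has rank $r$ both generically and at $t=0$. By the formal constant rank theorem, each $(z_\lambda/z_\mu)(t)$ is a power series in $g_1(t)-g_1,\ldots,g_r(t)-g_r$.

Let $X'$ be defined over $\kappa$ by forms of degree at most $b$. Fix $\nu$, and put $\ell=(b+1)\nu$. Substitute $t=w_1\tau+\cdots+w_\ell\tau^\ell$, where $w_j$ is a $q$-tuple of variables of weight $j$, and let $g^{[j]}\in\K[w]$ be the coefficient of $\tau^j$ in $g(t)$. For $1\leqslant j\leqslant\ell$,
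\begin{equation}\label{linear}
g^{[j]}=\langle Dg,w_j\rangle+(\text{terms of ordinary degree at least }2).
\end{equation}
So the $g_s^{[j]}$, for $s\leqslant r$ and $1\leqslant j\leqslant\ell$, freely generate a graded subalgebra $R\subset\K[w]$. It contains all the $(z_\lambda/z_\mu)^{[j]}$ with $j\leqslant\ell$. We estimate the height of its part $R_m$ of weight $m$, with respect to the monomial basis of $\K[w]$, as $m\to\infty$.

\begin{claim}\label{lower}
One has $\displaystyle\frac{\hgt(R_m)}{\dim R_m}\geqslant\frac m{r\ell}\Big(1+\frac12+\cdots+\frac1\ell+o(1)\Big)\hgt(E)$.
\end{claim}

\begin{proof}
By \eqref{linear}, the parts of lowest ordinary degree of the monomials in the $g_s^{[j]}$ of weight $m$ form a basis of
$$R_m^0=\bigoplus_{n_1+2n_2+\cdots+\ell n_\ell=m}\Sym^{n_1}E\otimes\cdots\otimes\Sym^{n_\ell}E.$$
The Pl\"ucker vector of $R_m^0$ is obtained from that of $R_m$ by replacing some coordinates by zero. Hence $\hgt(R_m)\geqslant\hgt(R_m^0)$. Computing degrees of subbundles, we find that $\hgt(R_m^0)/\dim R_m$ equals $\hgt(E)/r$ times the average of $\sum n_j$ over these monomials. By equidistribution of lattice points in a simplex, each of the $r\ell$ variables carries on average the weight $(1+o(1))m/(r\ell)$. So $n_j$ has average $(1+o(1))m/(j\ell)$.
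\end{proof}

\begin{claim}\label{upper}
One has $\displaystyle\frac{\hgt(R_m)}{\dim R_m}\leqslant\frac{4(b+1)^2m}{\ell}\hgt(z)+O(1)$.
\end{claim}

\begin{proof}
Let $J\subset R$ be the ideal generated by the Wronskians of the jet $(z/z_0)(t)$. Let $I\subset R$ be generated by the $g_s^{[j]}$ with $j\leqslant b\nu$. This jet satisfies the equations of $X'$. So Lemma \ref{wronskian}(iii) and the Nullstellensatz give $I^c\subset J$ for some $c$.

Denote by $y$ the remaining variables $g_s^{[j]}$, $j>b\nu$. The space $R_m$ has a basis, adapted to the $J$-adic filtration, consisting of products
\begin{equation}\label{basis}
W^\alpha y^{\alpha'}\omega .
\end{equation}
Here $W^\alpha$ is a monomial in the Wronskians, $\omega$ is a monomial of degree less than $c$ in the generators of $I$, and the products with $|\alpha|=v$ lift a basis of $(J^v/J^{v+1})_m$. Changing \eqref{basis} by an element of $J^{|\alpha|+1}\cap R_m$ does not change the exterior product of the basis. We bound the poles of this exterior product point by point.

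Let $A_i$ be the divisor $z_i^*(z_0=0)$ on $\Gamma_i$. Fix an index $\mu$, put $\zeta=z/z_\mu$, and consider the points of $\Gamma_i$ at which all the $\zeta_\lambda$ are regular. As $\mu$ varies, these points cover $\Gamma_i$. By tameness, the coefficients of the $\zeta_\lambda^{[j]}$ have poles there bounded by a divisor of degree $o(N_i)$. Up to such a divisor, Lemma \ref{wronskian}(i) bounds the poles of each Wronskian by $(\ell+1)A_i$. Next, for $g_s=\zeta_\lambda/\zeta_0$ and $b\nu<j\leqslant\ell$,
$$g_s^{[j]}=\frac{\zeta_0\zeta_\lambda^{[j]}-\zeta_\lambda\zeta_0^{[j]}}{\zeta_0^2}+\iota,\qquad\iota\in I,$$
because every non-linear term has a factor of positive weight at most $\ell/2\leqslant b\nu$. The first summand has poles bounded by $2A_i$, again up to degree $o(N_i)$.

Expand $y^{\alpha'}$ accordingly, and discard the terms having at least $c$ factors $\iota$, which lie in $J$. The poles of the modified element \eqref{basis} at the points considered are bounded by
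$$\big((\ell+1)|\alpha|+2|\alpha'|\big)(A_i+B_i)+A_i'.$$
Here the effective divisors $B_i$ and $A'_i$ can be chosen independently of $m$ and $\mu$, with $\deg B_i=o(N_i)$ and $\deg A'_i=O(N_i)$. The divisor $A_i'$ accounts for $\omega$ and the remaining factors $\iota$, whose coefficients have finite height. For fixed $m$ only finitely many identities have been used, so they hold for almost all $i$. Finally, Lemma \ref{wronskian}(ii) gives $|\alpha|\nu^2/2+|\alpha'|b\nu\leqslant m$, whence
$$(\ell+1)|\alpha|+2|\alpha'|\leqslant\frac{2(\ell+1)}{\nu^2}\,m\leqslant\frac{4(b+1)^2}{\ell}\,m.$$
Summing over the basis proves the claim.
\end{proof}

Letting $m\to\infty$ in Claims \ref{lower} and \ref{upper}, we obtain
$$\Big(1+\frac12+\cdots+\frac1\ell\Big)\hgt(E)\leqslant4r(b+1)^2\hgt(z).$$
As $\nu$ is arbitrary, $\hgt(E)=0$.
\end{proof}

\section{On constant curves in generic hypersurfaces}\label{sec:main}

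\subsection{Families of double covers}

In this subsection the base field is algebraically closed of characteristic zero. Let $\Phi\neq0$ be a form of degree $2p$ on $\P^m$. For a form $P$ of degree $p$, consider the double cover of $\P^m$
$$X_P:=\{y^2=P^2-\Phi\}\simeq\{uv=\Phi,\ u+v=2P\}.$$

\begin{lem}\label{cover}
Let the coefficients of $P$ be algebraically independent over the base field. Then, over any algebraically closed field containing them:
\begin{enumerate}
\item[(i)] if $p\geqslant m+1$, no component of $X_P$ is uniruled;
\item[(ii)] if $p\geqslant2m$, every rational curve of $X_P$ lies over $(\Phi=0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal Q$ be the hypersurface $(uv=\Phi)$ in the total space of $\Oc(p)^{\oplus2}$, and let $H$ be the pull-back of $\Oc(1)$. The section $u+v$ and the forms of degree $p$ span a base point free space $V\subset H^0(\mathcal Q,pH)$, whose generic member is $X_P$.

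Let $\Sigma$ be a resolution of an irreducible subvariety of $\mathcal Q$ not lying over $(\Phi=0)$, and let $s$ be the dimension of its image in $\P^m$. We claim that
\begin{equation}\label{effective}
H^0\big(\Sigma,K_\Sigma+(s+1)H\big)\neq0.
\end{equation}
A general projection to $\P^s$ gives $\eta\in H^0(\P^m,\Omega^s(s+1))$ with non-zero pull-back to $\Sigma$. This suffices if $\dim\Sigma=s$. Otherwise $\dim\Sigma=s+1$, and we take $\eta\wedge du/u$, which does not depend on the trivialization of $\Oc(p)$. It has at most simple poles, along prime divisors on which $u$, hence $\Phi$, vanishes. The image of such a divisor has dimension less than $s$. So $\eta$ restricts to zero on it, the residue vanishes, and there is no pole. This proves \eqref{effective}. Applied to $\mathcal Q$ itself, it yields (i) by Bertini's theorem and adjunction.

For (ii) we follow the argument of Clemens and Ein. If (ii) fails, there are a smooth irreducible variety $B$, a smooth map $B\to V$, $t\mapsto\sigma_t$, and a family of rational curves $\varphi_t:\P^1\to(\sigma_t=0)$ not lying over $(\Phi=0)$. Let $\Sigma$ resolve the variety which they sweep out. Shrink $B$ so that the family lifts to $\Sigma$. Fix a general $t$, and put $\delta=\deg\varphi_t^*H>0$. On $\P^1$ we have maps
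$$T_tB\otimes\Oc\longrightarrow\varphi_t^*T_\Sigma\xrightarrow{\ d\sigma_t\ }\varphi_t^*(pH).$$
The first is generically surjective. The composite is, up to sign, the surjection $T_tB\to V$ followed by evaluation. In particular $d\sigma_t$ is surjective, and by \eqref{effective} its kernel $\mathcal N$ satisfies $\deg\mathcal N\leqslant(s+1-p)\delta$.

The kernel of the composite is an iterated extension of trivial bundles and the pull-back of $M_p:=\ker\big(H^0(\Oc(p))\otimes\Oc\to\Oc(p)\big)$. Since $M_p(1)$ is generated by the linear syzygies between monomials, this kernel becomes nef after twisting by $H$. It maps generically onto $\mathcal N$, so $\mathcal N(H)$ is nef. Dividing $\mathcal N$ by the saturation of $T_{\P^1}$ gives
$$\deg\mathcal N\geqslant2-(\dim\Sigma-2)\delta>-(s-1)\delta.$$
Therefore $p<2s\leqslant2m$, a contradiction.
\end{proof}

We also need a lemma on linear systems. Let $V_j$ be the space of forms of degree $j$ in $m+1$ variables. For $Q\in V_j$ and $w\in V_d^*$, define $Q\ctr w\in V_{d-j}^*$ by $(Q\ctr w)(Q')=w(QQ')$.

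\begin{lem}\label{contraction}
Suppose that $m+1\leqslant d-1$, and let $U\subset V_d^*$ be a subspace. If $w\mapsto Q\ctr w$ is injective on $U$ for some $Q\in V_{d-1}$, then $w\mapsto P\ctr w$ is injective on $U$ for general $P\in V_{d-2}$.
\end{lem}

\begin{proof}
Stratify $U\setminus\{0\}$ by smooth varieties $U'$ on which the maps $Q\mapsto Q\ctr w$ have constant rank on $V_{d-2}$ and on $V_{d-1}$. For $j=d-2,d-1$, the scheme
$$\mathcal I_j:=\{(w,Q)\in U'\times V_j\mid Q\ctr w=0\}$$
is a vector bundle over $U'$. If the conclusion fails, then $\mathcal I_{d-2}\to V_{d-2}$ is dominant for some stratum, hence submersive at some $(w,P)$. This means that $V_{d-2}\ctr w\subset P\ctr T_wU'$.

By Green's hyperplane restriction theorem \cite{Gre89}, a subspace of $V_j$ of codimension at most $j$ surjects onto $V_j/LV_{j-1}$ for a general linear form $L$. Apply this to the annihilator of $w$ in $V_{d-1}$, which has codimension at most $m+1\leqslant d-1$. We get
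$$V_{d-1}\ctr w=(LV_{d-2})\ctr w\subset(LP)\ctr T_wU'.$$
So $\mathcal I_{d-1}\to V_{d-1}$ is submersive at $(w,LP)$, hence dominant. This contradicts the hypothesis, since injectivity is an open condition.
\end{proof}

\subsection{Upper bounds for a Hilbert function}\label{sec:upper}

From now on we assume that Theorem \ref{B} fails for $X=(F=0)$. We choose $\mathfrak B$ to contain the coefficients of $F$, and we write $k(F)$ for the field which they generate over $k$. Take an increasing sequence $Z_i$ of proper closed subsets of $X$ such that every proper closed subset defined over $k(F)$ lies in some $Z_i$. There are $(\Gamma_i,f_i,\beta_i)$ with
$$f_i(\Gamma_i)\not\subset Z_i,\qquad\Ram_k(\beta_i)<N_i/i,\qquad N_i:=\deg f_i^*\Oc(1).$$
We are thus in the setting of \S\ref{sec:small}. The $f_i$ define a point $x=(1:x_1:\cdots:x_n)\in X(K)$ of height one, which is a generic point of $X$ over $k(F)$. Since $X$ is not uniruled, \emph{no rational curve of $X_\K$ passes through $x$}. Hence no uniruled subvariety of $X_\K$ contains $x$.

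Let $Y\subset X_\Sm$ be the Zariski closure of $x$ over $\Sm$. It has positive dimension, because $\hgt(x)\neq0$. Let $h$ be its Hilbert function and $\Lambda\simeq\P^\rho$ its linear span. After permuting the variables $T_1,\ldots,T_n$, the space $\Lambda$ has equations
$$T_j=L_j:=\sum_{l=0}^\rho s_{jl}T_l\quad(\rho<j\leqslant n),\qquad s_{jl}\in\Sm.$$

\begin{prop}\label{upperh}
Let $\rho\leqslant m\leqslant n$ and $1\leqslant e\leqslant d/2$. Then
$$h(e)\leqslant(\rho+1)(n-m)+m$$
in each of the following cases:
$$\text{\rm(a)}\ (m,e)=(n,1);\qquad\text{\rm(b)}\ (m,e)=(n-1,2);\qquad\text{\rm(c)}\ d-e\geqslant2m.$$
\end{prop}

\begin{proof}
Let $\Pi\simeq\P^m$ be the linear space $(T_j=L_j,\ j>m)$, with coordinates $T_0,\ldots,T_m$, and let $G=F|_\Pi$. As $x\in\Pi$, we have $\Pi\not\subset X$, so $G\neq0$. Take a form $P(T_0,\ldots,T_m)$ of degree $d-e$ which is fresh with respect to $F$, $x$ and the $s_{jl}$. Put
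$$\Phi=T_0^{d-2e}G,\qquad\Delta=P^2-\Phi,\qquad z=(x,P(x))\in X_P=\{y^2=\Delta\}.$$
We embed $X_P$ by $y$ and the monomials of degree $d-e$. Then $z$ has finite height.

\begin{claim}\label{norat}
No rational curve of $X_P$ passes through $z$.
\end{claim}

\begin{proof}
In case (c), such a curve would lie over $(\Phi=0)$ by Lemma \ref{cover}(ii). Since $T_0(x)\neq0$, its image would be a rational curve of $X$ through $x$, which is impossible.

In cases (a) and (b) we have $d-e\geqslant m+1$. By Lemma \ref{cover}(i), it suffices to show that $x_1,\ldots,x_m$ are algebraically independent over $k(\Delta)$. We compute in $\Omega_{\K/k}$, differentiating forms coefficient by coefficient. Since $x$ is generic on $X$, the coefficients of $dF$ and the $dx_j$ satisfy, up to a scalar, the single relation
\begin{equation}\label{relation}
(dF)(x)+\sum_{j=1}^n\frac{\partial F}{\partial T_j}(x)\,dx_j=0.
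\end{equation}
Consider the subspace, defined over $k(G,x)$,
$$U:=\{w\in V_d^*\mid w(dG)\in\langle dx_1,\ldots,dx_m\rangle\}.$$

Let us check that $w\mapsto P\ctr w$ is injective on $U$. In case (a), $U$ is spanned by the evaluation at $x$, and $P(x)\neq0$. In case (b), put $Q=(\partial F/\partial T_n)|_\Pi$, so that $dG=(dF)|_\Pi+Q\,dL_n$. If $w\in U$ and $Q\ctr w=0$, then $w((dF)|_\Pi)$ is a combination of the $dx_j$. By \eqref{relation}, $w$ is a multiple of the evaluation at $x$. As $Q(x)\neq0$, this forces $w=0$. Lemma \ref{contraction} now applies, since $m+1=n\leqslant d-1$ and $P$ is generic over $k(G,x)$.

Suppose that $\sum_{j\leqslant m}c_j\,dx_j=\theta(d\Delta)$ for some $\theta\in V_{2d-2e}^*$. We have
$$d\Delta=2P\,dP-T_0^{d-2e}dG,$$
and the coefficients of $dP$ are linearly independent modulo those of $dG$ and the $dx_j$. Hence $P\ctr\theta=0$. So $w:=T_0^{d-2e}\ctr\theta$ lies in $U$ and satisfies $P\ctr w=0$. It follows that $w=0$, then that $\sum c_j\,dx_j=0$, and finally that all $c_j=0$ by \eqref{relation}. This is the required independence.
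\end{proof}

Let $\mathfrak D$ be spanned by the $\partial_a$, where $a$ runs over the coefficients of $F$ and $P$. For a form $\lambda\in\Sm[T_0,\ldots,T_m]$ of degree $e$, let $D_\lambda\in\mathfrak D$ be the derivation with
$$D_\lambda F=2P\lambda,\qquad D_\lambda P=T_0^{d-2e}\lambda.$$
It depends linearly on $\lambda$. Impose the $(\rho+1)(n-m)$ conditions $D_\lambda s_{jl}=0$ for $j>m$, which are linear over $\Sm$. Then $D_\lambda G=2P\lambda$, so $D_\lambda\Delta=0$. By Claim \ref{norat}, Theorem \ref{bb} applies with $\kappa=k(\Delta)$. Thus at most $m$ further linear conditions over $\Sm$ ensure that $D_\lambda x_j=0$ for $j\leqslant m$. For such $\lambda$,
$$0=D_\lambda\big(G(x)\big)=2P(x)\lambda(x),$$
so $\lambda$ vanishes on $Y$. The proposition follows.
\end{proof}

Case (a) gives $\rho+1=h(1)\leqslant n$. Hence case (b) is available, and
\begin{equation}\label{h2}
h(2)\leqslant n+\rho.
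\end{equation}

\subsection{Lower bounds for the Hilbert function}

Put
$$h_0(e):=\sum_{j=0}^e\big(j(\rho-1)+1\big)=(\rho-1)\frac{e(e+1)}2+e+1.$$
We use three classical facts \cite[Chapter III]{ACGH}. The first difference of the Hilbert function of a variety is at least the Hilbert function of a general hyperplane section. A general hyperplane section of a nondegenerate integral curve of degree $\delta$ in $\P^\rho$ imposes at least $\min(\delta,j(\rho-1)+1)$ conditions on forms of degree $j$ (Castelnuovo). A line bundle of degree $\delta\in[0,2g-2]$ on a smooth curve of genus $g$ has at most $\delta/2+1$ independent sections (Clifford).

\begin{lem}\label{castelnuovo}
Let $\Sigma\subset\P^\rho$ be irreducible and nondegenerate, of dimension at least two. Then $h_\Sigma\geqslant h_0$. If $h_\Sigma(2)<4\rho-2$, then $\Sigma$ is a surface of degree at most $2\rho-4$. If $\Sigma$ is a surface of degree at most $2\rho-3$, it is uniruled.
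\end{lem}

\begin{proof}
A general hyperplane section is irreducible, nondegenerate and of positive dimension, so its Hilbert function is at least $j(\rho-1)+1$. This gives $h_\Sigma\geqslant h_0$. If $\dim\Sigma\geqslant3$, or if $\Sigma$ is a surface of degree at least $2\rho-3$, this section imposes at least $3\rho-3$ conditions on quadrics, by the first assertion or by Castelnuovo's bound. Then $h_\Sigma(2)\geqslant4\rho-2$. Finally, on a resolution of a non-uniruled surface one has $K\cdot H\geqslant0$. A general hyperplane section then has $2g-2\geqslant\deg\Sigma$, and Clifford's bound gives $\deg\Sigma\geqslant2\rho-2$.
\end{proof}

\begin{prop}\label{lowerh}
One has $\rho\geqslant3$, $h(2)\geqslant4\rho-2$, and $h(e)\geqslant h_0(e)$ for $e\leqslant d$. If $\rho=3$, then $h(3)=20$.
\end{prop}

\begin{proof}
If $\dim Y\geqslant2$, this follows from Lemma \ref{castelnuovo}, since $Y$ is not uniruled. Assume then that $Y$ is a curve of degree $\delta$, with normalization $\widetilde Y$ of genus $g$. As $Y$ contains the generic point $x$, it belongs to a family of curves covering $X$. Its normal sheaf is therefore generically generated, and $2g-2\geqslant K_X\cdot Y\geqslant\delta$. In particular $g\geqslant2$ and $\rho\geqslant2$. Writing $r+1=h^0(\widetilde Y,\Oc(1))$, we have $\rho\leqslant r\leqslant\delta/2$. Castelnuovo's bound gives $h(2)\geqslant3\rho$, so \eqref{h2} yields
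$$d\geqslant n+2\geqslant2\rho+2.$$
Let $\mathfrak D$ now be spanned by the $\partial_a$ for the coefficients $a$ of $F$. Thus $D\mapsto DF$ identifies $\mathfrak D$ with the space of forms of degree $d$ over $\Sm$. The next claim is Grauert's argument for the geometric Mordell conjecture \cite{Gra65}.

\begin{claim}\label{isotrivial}
For each $D\in\mathfrak D$, the derivation $D|_\Sm$ lifts to a derivation of $\Oc_{\widetilde Y}$.
\end{claim}

\begin{proof}
The local lifts form a torsor $\mathcal T$ under $T_{\widetilde Y}$, namely the space of splittings of an extension $0\to\Oc\to\mathcal E\to K_{\widetilde Y}\to0$. Suppose that it is non-trivial. On a curve in characteristic zero, a non-split extension of an ample line bundle by $\Oc$ is ample \cite{Gie71}. Hence $\mathcal T=\P(\mathcal E)\setminus\P(K_{\widetilde Y})$ is affine.

The derivation $D:\Sm(x)\to\K$ defines a $\K$-point $\xi$ of $\mathcal T$ above $x$. Embed $\widetilde Y$ in a projective space over $\Sm$, and let $\psi$ be a regular function on $\mathcal T$. In each standard chart, $\psi(\xi)$ is a polynomial over $\Sm$ in the affine coordinates $\zeta_\lambda$ of $x$ and in the $D\zeta_\lambda$. At each point of $\Gamma_i$, the coordinates of some chart are regular. So tameness shows that $\psi(\xi)$ has $o(N_i)$ poles, that is, $\psi(\xi)\in\Sm$. As $\mathcal T$ is affine, $\xi$ is defined over $\Sm$. Then so is $x$, a contradiction.
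\end{proof}

Suppose that $D\in\mathfrak D$ kills all the $s_{jl}$. Applying its lift to the coordinates of $\Lambda$ gives a section $v$ of $T_\Lambda|_{\widetilde Y}$, and $(DF)|_{\widetilde Y}$ is minus the derivative of $F|_\Lambda$ along $v$. Hence
$$h(d)\leqslant(\rho+1)(n-\rho)+h^0(T_\Lambda|_{\widetilde Y}).$$
Multiplication by a non-zero section, from $H^1(\Oc_{\widetilde Y})$ to $H^1(\Oc_{\widetilde Y}(1))$, has a kernel of dimension $\delta-r$. So the Euler sequence gives $h^0(T_\Lambda|_{\widetilde Y})\leqslant\rho r+\rho+\delta$. Altogether,
\begin{equation}\label{hd}
h(d)<(\rho+1)(d-\rho-1)+\frac{\rho+2}2\,\delta.
\end{equation}

Suppose that $\delta\leqslant d(\rho-1)+1$. The function $j\mapsto\min(\delta,j(\rho-1)+1)$ is concave and takes the value $\delta$ at $j=d$, so $h(d)>(d+1)\delta/2$. Then \eqref{hd} forces $\delta\leqslant2\rho+1$, and hence $h(d)<(\rho+1)d+\rho/2$. On the other hand, $\delta\geqslant2\rho$ and Castelnuovo's bound give $h(d)\geqslant2\rho d-\rho$. These are incompatible for $\rho\geqslant2$ and $d\geqslant6$.

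Therefore $\delta>d(\rho-1)+1$. It follows that $h(e)\geqslant h_0(e)$ for $e\leqslant d$. It also follows that $\rho\geqslant3$, because a plane curve in $X$ through $x$ has degree at most $d$. Inserting $h_0(d)$ in \eqref{hd}, we get
$$(\rho+2)\frac\delta d>(\rho-1)d-(\rho+1)+\frac{2(\rho+1)^2}d\geqslant2(\rho^2-1),$$
since the middle term increases with $d$ for $d\geqslant2\rho+2$. Thus $\delta>(2\rho-4)d$, and $\delta>3d$ if $\rho=3$. An irreducible surface in $\Lambda$ of degree at most $2\rho-3$ containing $Y$ is uniruled, so it is not contained in $X$. By B\'ezout's theorem, $Y$ lies on no surface of degree at most $2\rho-4$ in $\Lambda$, and on no cubic surface if $\rho=3$. In the latter case $h(3)=20$.

It remains to exclude $h(2)<4\rho-2$. In that case Lemma \ref{castelnuovo} and the preceding paragraph show that $Y$ is an irreducible component of the intersection of the quadrics of $\Lambda$ containing it. Take a reduced echelon basis of these quadrics, and then $\rho-1$ general combinations of it with rational coefficients. The curve $Y$ is a component of their intersection, and each of them has at most $h(2)$ coefficients outside $\mathbb Q$. If $D\in\mathfrak D$ kills these coefficients and the $s_{jl}$, it kills a field of definition of $Y$. It then preserves the ideal of $Y$, so $DF$ vanishes on $Y$. Using \eqref{h2}, we find
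$$h(d)\leqslant(\rho+1)(n-\rho)+(\rho-1)(n+\rho)<2\rho d.$$
This contradicts $h(d)\geqslant h_0(d)>(\rho-1)d^2/2$, as $\rho\geqslant3$ and $d\geqslant8$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

We keep the assumption of \S\ref{sec:upper} and derive a contradiction.

\begin{proof}[Proof of Theorem \ref{B}]
By \eqref{h2} and Proposition \ref{lowerh}, $4\rho-2\leqslant n+\rho$. Hence $d\geqslant3\rho$. Put
$$e:=\min\big(d-2\rho,\lfloor d/2\rfloor\big)\geqslant\rho\geqslant3.$$
Case (c) of Proposition \ref{upperh}, with $m=\rho$, gives
\begin{equation}\label{final}
h(e)\leqslant(\rho+1)(d-\rho-2)+\rho.
\end{equation}

Suppose that $e<d-2\rho$. Then $e\geqslant2\rho$ and $d\leqslant2e+1$, so the right-hand side of \eqref{final} is less than $2(\rho+1)e$. But $h(e)\geqslant h_0(e)>e(e+2)\geqslant2(\rho+1)e$, a contradiction.

Suppose that $e=d-2\rho$. The difference between $h_0(e)$ and the right-hand side of \eqref{final} is
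$$(\rho-1)\frac{e(e+1)}2-\rho e-\rho^2+3.$$
It increases with $e$. It is positive for $e=\rho\geqslant4$, and for $(\rho,e)=(3,4)$. The only case left is $(\rho,e)=(3,3)$, where $d=9$. There \eqref{final} reads $h(3)\leqslant19$, whereas $h(3)=20$ by Proposition \ref{lowerh}. The theorem is proved.
\end{proof}

\subsection{Proof of Theorem \ref{A} and Corollary \ref{Cor}}

\begin{proof}[Proof of Theorem \ref{A}]
Let $f:\Gamma\to X$ be the normalization of a constant curve. Choose a model of $\Gamma$ over $k$ and a non-constant function $\beta$ on that model. Its branch points lie in $\P^1(k)$, so $\Ram_k(\beta)=0$. As $\deg f^*\Oc(1)>0$, Theorem \ref{B} gives $f(\Gamma)\subset Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Let $\varphi:V_\C\dashrightarrow X$ be non-constant. We may assume that $V$ is affine. Fix $v_0\in V(k)$ in the domain of $\varphi$. The points $v\in V(k)$ of this domain with $\varphi(v)\neq\varphi(v_0)$ are Zariski dense in $V_\C$. Each of them is joined to $v_0$ by an irreducible curve defined over $k$, and $\varphi$ induces a non-constant map from its smooth projective model to $X$. By the preceding proof, the image of this map lies in $Z$. Hence $\varphi(v)\in Z$ for a dense set of points $v$, and the corollary follows.
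\end{proof}

\end{document}
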